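\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Nw}{\mathcal{N}_w}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{A Pisot dichotomy for Presburger arithmetic with a morphic word}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The expansion of Presburger arithmetic by a primitive morphic word is decidable if the word is of Pisot type, and defines multiplication otherwise. For an arbitrary word, decidability forces every minimal subshift of its orbit closure to be a finite-to-one extension of a rotation.
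\end{abstract}

\maketitle

\section{Introduction}

Let $w$ be an infinite word over a finite alphabet $\Sigma$, and let $\Nw$ be the expansion of $(\N,+)$ by the sets $\{x : w(x)=a\}$ for $a\in\Sigma$. We call $w$ \emph{primitive morphic} if $w=\Theta(u)$, where $u$ is a fixed point of a primitive substitution $\tau$ and $\Theta$ is a non-erasing morphism. The pair $(\tau,\Theta)$ is then a \emph{presentation} of $w$. By Durand \cite{durand13}, these are exactly the uniformly recurrent morphic words. We say $w$ is \emph{of Pisot type} if, in some presentation, the dominant eigenvalue $\theta$ of $\tau$ is a Pisot number and, for each letter $b$, the lengths $|\Theta\tau^n(b)|$ eventually satisfy the linear recurrence given by the minimal polynomial of $\theta$. Integers greater than $1$ count as Pisot numbers. The Thue--Morse, Fibonacci and Tribonacci words are of Pisot type.

\begin{thmA} Let $w$ be primitive morphic. Then the following are equivalent:
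\begin{itemize}
\item[(i)] the first-order theory of $\Nw$ is decidable,
\item[(ii)] $\Nw$ does not define multiplication,
\item[(iii)] $w$ is of Pisot type.
\end{itemize}
If these hold and $w$ is not periodic, then the dominant eigenvalue in \emph{every} presentation of $w$ is a Pisot number.
\end{thmA}

The implication from (iii) to (i) belongs to a line of work by B\"uchi \cite{buchi}, Bruy\`ere and Hansel \cite{bh}, and Carton, Couvreur, Delacourt and Ollinger \cite{ccdo}. It is the basis of automatic theorem proving in combinatorics on words (see \cite{shallit}), and it raises the question of whether the Pisot hypothesis can be removed. With the order in place of addition, every morphic word has a decidable monadic theory \cite{ct}. With addition, the characteristic word of the squares is a morphic counterexample, but it is not recurrent. Berend and Frougny \cite{bf} showed that normalization in a real base can be done by finite automata, for all digit sets, only if the base is Pisot. This obstructs the known decision procedure, but does not exclude others. To our knowledge, the decidability of $\Nw$ was open for the primitive morphic words that are not of Pisot type.

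Theorem A settles all these cases. In particular, a non-periodic fixed point of a primitive substitution with irreducible characteristic polynomial has a decidable theory if and only if the substitution is Pisot. For instance, the fixed point of $0\mapsto 0111$, $1\mapsto 0$ defines multiplication.

The method also applies without any self-similarity. Let $X_w\subseteq\Sigma^{\Z}$ be the subshift of all two-sided words whose finite factors occur in $w$. Recall that the maximal equicontinuous factor of a minimal subshift is a rotation of a compact abelian group.

\begin{thmB} Let $w$ be any infinite word over a finite alphabet.
\begin{itemize}
\item[(i)] If the theory of $\Nw$ is decidable, then there is $C\in\N$ such that every minimal subshift of $X_w$ is an at most $C$-to-one extension of its maximal equicontinuous factor.
\item[(ii)] If $X_w$ contains an infinite, topologically weakly mixing minimal subshift, then $\Nw$ defines multiplication.
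\end{itemize}
\end{thmB}

For example, (ii) applies to the Chacon word \cite{chacon}. This word is the image of the fixed point of $a\mapsto aba$, $b\mapsto abb$ under $a\mapsto0$, $b\mapsto 01$. The dominant eigenvalue here is $3$, so the condition on lengths in the definition of Pisot type cannot be dropped.\\

Both proofs rest on the idea behind Hieronymi's definable Baire Category Theorem \cite{baire}: the best approximations of a single element form a definable sequence, which can be extended one step at a time and so can stand in for a recursion. We approximate a natural number by the positions at which long prefixes of $w$ reappear. This makes all iterates of a substitution uniformly definable. Shifting digits then gives an approximate multiplication by $\theta$, and outside the Pisot case its failure to be linear is enough to define multiplication.

Several refinements of this idea are also due to others. The use of one element to select stages and another to carry data is taken from Fornasiero and Hieronymi \cite{fh}. Hieronymi and Walsberg \cite{hw} obtained monadic quantification from approximations in the real line. Related codings have given undecidability over $(\N,+)$ for sets of arithmetic origin, in work of Hieronymi and Schulz \cite{hs} and of Karimov, Nieuwveld and Ouaknine \cite{kno}. The last step towards Theorem A is an argument of Elgot and Rabin \cite{er}, in the form used by Villemaire \cite{villemaire}.

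\subsection*{Notation} Definable means first-order definable in $\Nw$. For a word $\xi$ we write $\xi[x,y)$ for $\xi(x)\cdots\xi(y-1)$, and $T$ is the shift. When a one-sided word $\xi$ is under discussion, we set
\[
\alpha(x):=\sup\{\ell : \xi[x,x+\ell)=\xi[0,\ell)\},\qquad O_L:=\{x\in\N:\alpha(x)\geq L\},
\]
and $\lambda_L(x):=\max\big(O_L\cap[0,x]\big)$. Thus $\alpha(0)=\infty$. For $\xi=T^aw$ these objects are definable, uniformly in $a$. We write $f\asymp g$ if $f/g$ lies between two positive constants. In estimates, $C$ is a positive constant whose value may change from line to line.

\section{Facts about words and their theories}

\noindent We begin with two standard criteria.

\begin{fact}\label{criteria}
\begin{itemize}
\item[(i)] Let $(I_p,\sim_p)_p$ be a definable family of finite sets $I_p\subseteq\N$ with equivalence relations $\sim_p$. If every finite linear order with an equivalence relation is isomorphic to some $(I_p,<,\sim_p)$, then the theory of $\Nw$ is undecidable.
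\item[(ii)] If a definable family of subsets of $\N$ contains every finite subset of $\N$, then multiplication is definable.
\end{itemize}
\end{fact}
\begin{proof} (i) Attach a finite directed graph to $p$. Its vertices are the classes other than the class $\#$ of $\min I_p$. There is an edge from $v$ to $v'$ if some element of $v$ is immediately followed in $I_p$ by an element of $v'$. Every finite directed graph arises: list $\#,v$ for each vertex and $\#,v,v'$ for each edge. So finite satisfiability for one binary relation reduces to the theory of $\Nw$. It is undecidable by Trakhtenbrot's theorem (see \cite{bgg}).\newline
(ii) A positive $x$ divides $y$ iff some member $G$ of the family contains $y$, and every non-zero $z\in G$ satisfies $z\geq x$ and $z-x\in G$. Hence $x^2+x=\operatorname{lcm}(x,x+1)$ is definable, and so is multiplication.
\end{proof}

\noindent Let $(\tau,\Theta)$ be a presentation of $w$. We always name the letters of $\tau$ by $1,2,\dots$, so that the fixed point $u$ begins with $1$. For a finite word $p$ put $h_n(p):=|\Theta\tau^n(p)|$. By the Perron--Frobenius theorem, $h_n(p)/\theta^n$ has a positive limit when $p$ is non-empty.

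The word $w$ is the concatenation of the \emph{$n$-blocks} $\Theta\tau^n(u(0)),\Theta\tau^n(u(1)),\dots$. Given $x\in\N$, let $x_n$ be the first position of the $n$-block containing position $x$, and let $b_n$ be the letter of $u$ from which this block comes. Then $x_n-x_{n+1}=h_n(p_n)$, where $p_nb_n$ is a prefix of $\tau(b_{n+1})$. We call $d_n(x):=(b_{n+1},p_n)$ the \emph{$n$-th digit} of $x$, and put $r(x):=x-x_0$. Both take finitely many values. We write $p_n(x)$ and $b_n(x)$ when $x$ needs to be specified. This is the numeration of Dumont and Thomas \cite{dt}, and the next fact is immediate from the nesting of the blocks.

\begin{fact}\label{digits} For every $x\in\N$,
\[
x=r(x)+\sum_n h_n(p_n(x)).
\]
Conversely, suppose that $p_nb_n$ is a prefix of $\tau(b_{n+1})$ for all $n$, that $p_n$ is empty and $b_n=1$ for all large $n$, and that $0\leq r<h_0(b_0)$. Then these data belong to exactly one $x$.
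\end{fact}

\noindent We include the usual proof of the following fact, in order to cover our exact hypothesis.

\begin{fact}[cf. \cite{bf,bh,ccdo}]\label{pisotdec} If $w$ is of Pisot type, then the theory of $\Nw$ is decidable.
\end{fact}
\begin{proof} After replacing $\Theta$ by some $\Theta\tau^n$, the recurrence holds from the start. So $h_n(p)=\Tr(\kappa(p)\theta^n)$, where $\kappa(p)\in\Q(\theta)$ is additive in $p$ and $\Tr$ is the trace to $\Q$. Represent $x$ by $r(x)$ and its digits. By Fact \ref{digits} the representations form a regular language, and $w(x)$ is determined by $r(x)$ and $d_0(x)$.

Given $x,y,z$, put $a_n:=\kappa(p_n(x))+\kappa(p_n(y))-\kappa(p_n(z))$ and $c_n:=\sum_{i\geq n}a_i\theta^{i-n}$. Then $c_n=\theta c_{n+1}+a_n$ and
\[
x+y-z=r(x)+r(y)-r(z)+\Tr(c_0).
\]
Since $\theta$ is Pisot, the images of the $c_n$ under the other embeddings of $\Q(\theta)$ are bounded independently of $x,y,z$. If $x+y=z$, it follows that $c_0$ is bounded, and hence so is $c_n=\theta^{-n}(c_0-\sum_{i<n}a_i\theta^i)$. All $c_n$ lie in the finitely generated group $\sum_b\Z[\theta]\kappa(b)$, so they then lie in a fixed finite set. Thus a finite automaton with the $c_n$ as states recognizes addition. Hence $\Nw$ is an automatic structure, and its theory is decidable.
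\end{proof}

\noindent Let $w$ be uniformly recurrent, $L\geq1$, and $O_L=\{y_0<y_1<\dots\}$. The finitely many words $w[y_i,y_{i+1})$ are the \emph{return words to $L$}. Number them $1,2,\dots$ in the order of their first appearance. The \emph{derived word} $w^{(L)}$ has the number of $w[y_i,y_{i+1})$ as its $i$-th letter.

\begin{fact}[\cite{durand98,dhs}]\label{durand} Let $w$ be primitive morphic and not periodic. Then $w$ is uniformly recurrent and has only finitely many derived words. Moreover, there is $K\in\N$ such that every factor of $w$ of length $\ell$ occurs in $w[0,K\ell)$, and no non-empty factor is a $K$-th power. In particular, $d+\alpha(d)<Kd$ for all $d>0$.
\end{fact}

\noindent For Theorem B we need Veech's description of the fibers of the maximal equicontinuous factor.

\begin{fact}[\cite{veech}]\label{veech} Let $Y$ be a minimal subshift, and let $\eta,\eta'\in Y$ have the same image in its maximal equicontinuous factor. For all neighborhoods $V$ of $\eta$ and $V'$ of $\eta'$ there are $s,s'\in\Z$ such that $T^s\eta\in V$, $T^{s'}\eta\in V$ and $T^{s-s'}\eta\in V'$.
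\end{fact}

\section{Best approximations}

In this section $\xi$ is a one-sided word that is recurrent and not periodic. So $\alpha$ is finite and unbounded on the positive integers. Comparing letters gives, for $d>0$,
\begin{equation}\label{copy}
\alpha(s)>d+\alpha(d)\quad\Longrightarrow\quad\alpha(s+d)=\alpha(d).
\end{equation}

\begin{defn} A number $z\leq x$ is a \emph{best approximation} of $x$ if $\alpha(z)>\alpha(z')$ for all $z'\in(z,x]$. Let $\St(x)$ be the set of differences between consecutive best approximations of $x$. A number $e>0$ is a \emph{record} if $\alpha(e)>\alpha(d)$ for all $d\in(0,e)$. For $e>0$ we write $x\ll e$ if $\alpha(e)>d+\alpha(d)$ for all $d\in(0,x]$.
\end{defn}

\noindent If $x\ll e$, then $x<e$, and $x'\ll e$ for all $x'\leq x$. For every $x$ there is a record $e$ with $x\ll e$. The following lemma plays the role of the extension step in \cite{baire}.

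\begin{lem}\label{onestep} Let $x\ll e$.
\begin{itemize}
\item[(i)] If $e$ is a record, then $\St(e+x)=\St(x)\cup\{e\}$.
\item[(ii)] If $\alpha(s)\geq\alpha(e)\geq L$, then $\lambda_L(s+x)=s+\lambda_L(x)$. Moreover, $\lambda_{\alpha(e)}(x)=0$.
\end{itemize}
\end{lem}
\begin{proof} (i) By \eqref{copy}, $\alpha(e+d)=\alpha(d)<\alpha(e)$ for $d\in(0,x]$. Hence for $z\in[0,x]$, the number $e+z$ is a best approximation of $e+x$ iff $z$ is a best approximation of $x$. Since $e$ is a record, the only best approximation of $e+x$ below $e$ is $0$.\newline
(ii) We have $s\in O_L$, and $\alpha(s+d)=\alpha(d)<\alpha(e)$ for $d\in(0,x]$ by \eqref{copy}. Both claims follow.
\end{proof}

\begin{defn} Let $x,y\in\N$ and $e\in\St(y)$. If $e=\max\St(y)$, put $\ent(y,x,e):=\lambda_{\alpha(e)}(x)$. Otherwise let $e'$ be the next larger element of $\St(y)$, and put
\[
\ent(y,x,e):=\max\{0,\ \lambda_{\alpha(e)}(x)-\lambda_{\alpha(e')}(x)\}.
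\]
A sequence $(e_1,s_1),\dots,(e_k,s_k)$ in $\N^2$ is \emph{spread} if, for each $i$, the number $e_i$ is a record, $\alpha(s_i)\geq\alpha(e_i)$, and $\sum_{j<i}(e_j+s_j)\ll e_i$.
\end{defn}

\noindent A spread sequence of any length can be recovered from two numbers.

\begin{prop}\label{coding} Let $(e_1,s_1),\dots,(e_k,s_k)$ be spread, $y:=\sum_ie_i$ and $x:=\sum_is_i$. Then $\St(y)=\{e_1<\dots<e_k\}$, and $\ent(y,x,e_i)=s_i$ for all $i$.
\end{prop}
\begin{proof} The first claim follows from Lemma \ref{onestep}(i) by induction on $k$. As the $e_i$ are records, $\alpha(e_1)<\dots<\alpha(e_k)$. So Lemma \ref{onestep}(ii) and induction on $k$ give $\lambda_{\alpha(e_i)}(x)=s_i+\dots+s_k$ for all $i\leq k$.
\end{proof}

\section{Proof of Theorem A}

Periodic words are of Pisot type, as the substitution $1\mapsto11$ shows. So let $w$ be primitive morphic and not periodic, and let $K$ be as in Fact \ref{durand}. We use the previous section with $\xi=w$. First we choose a presentation adapted to the sets $O_L$. The construction is a variant of the one in \cite{durand98}.

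\begin{lem}\label{levels} There are a presentation $(\tau,\Theta)$ of $w$, with dominant eigenvalue $\theta$, a definable function $F$ with $F(L)>L$ for all $L$, and numbers $L_n=F^n(L_0)$ such that
\begin{itemize}
\item[(i)] the $n$-blocks begin exactly at the elements of $O_{L_n}$, and $\Theta\tau^n(b)$ is the $b$-th return word to $L_n$,
\item[(ii)] every $\tau(b)$ begins with $1$ and contains each letter before its last position,
\item[(iii)] every $L_n$ is a value of $\alpha$, and $L_n\asymp\theta^n$.
\end{itemize}
\end{lem}
\begin{proof} Given $L$, let $e$ be the least positive element of $O_L$, and put
\[
F_1(L):=\min\{\alpha(x):x\in O_{L+e}\}.
\]
Then $F_1$ is definable, $F_1(L)\geq L+e$, and $O_{F_1(L)}=O_{L+e}$. For $L\geq1$, this set consists of those elements of $O_L$ at which the return word is $w[0,e)$. So the return words to $F_1(L)$ are obtained by cutting $w^{(L)}$ in front of each letter $1$ and replacing letters by return words to $L$.

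Different pieces of $w^{(L)}$ give different words in this way. Indeed, such a word $v$ is followed in $w$ by $w[0,L)$, so its decomposition is determined by the occurrences of $w[0,L)$ in $v\,w[0,L)$. Hence $w^{(L)}$ alone determines both $w^{(F_1(L))}$ and the morphism that expresses the new return words through the old ones.

By Fact \ref{durand}, the derived words along the $F_1$-orbit of $1$ are therefore eventually periodic. Let $q$ be a period, let $L_0>1$ lie in the periodic part of the orbit, and put $F:=F_1^q$ and $u:=w^{(L_0)}$. Let $\Theta_n(b)$ be the $b$-th return word to $L_n$. Then $w^{(L_n)}=u$ for all $n$, and there is a single substitution $\tau$ with $\tau(u)=u$ and $\Theta_{n+1}=\Theta_n\tau$ for all $n$. Every $\tau(b)$ begins with $1$. With $\Theta:=\Theta_0$ we get (i).

If two elements of $O_L$ are at distance $d>0$, then $L\leq d+\alpha(d)<Kd$. So the lengths of the factors $\tau^j(b)$ of $u$ tend to infinity with $j$. Since $w$ is uniformly recurrent, every letter occurs in $u$ with bounded gaps. After replacing $q$ by a multiple, (ii) holds, and in particular $\tau$ is primitive. Finally, $L_n$ is a value of $\alpha$ by the definition of $F_1$, and $h_{n-1}(1)\leq L_n<Kh_n(1)$ for $n\geq 1$.
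\end{proof}

\noindent Fix such data, and put $U_n:=h_n(1)$. This is the least positive element of $O_{L_n}$, so it is a record. We refer to $L_n$ as \emph{level $n$}. The levels were produced by a recursion, and we now remove that recursion.

\begin{lem}\label{monadic} The set $\mathcal L:=\{L_n:n\in\N\}$ is definable, and its finite subsets form a definable family.
\end{lem}
\begin{proof} Let $s_n$ be the least number with $\alpha(s_n)=L_n$. Whether $\alpha(s)=L_n$ depends only on $w[s,s+L_n+1)$. So $s_n\leq K(L_n+1)\leq C\theta^n$ by Fact \ref{durand}. For $n\geq1$ we have $0<U_{n-1}<U_n$, and hence
\[
L_{n-1}\leq\alpha(U_{n-1})<L_n=\alpha(s_n).
\]
By Fact \ref{durand}, $a\ll U_{n-1}$ whenever $Ka\leq L_{n-1}$. Since $L_{n-1}\asymp\theta^n$, there is $Q\geq1$ such that for all $n\geq1$
\[
\sum_{1\leq j\leq n-Q}(U_{j-1}+s_j)\ll U_{n-1}.
\]
Thus the pairs $(U_{n-1},s_n)$ form a spread sequence whenever $n$ runs through a finite set of positive integers that are congruent modulo $Q$. By Proposition \ref{coding}, the corresponding set of levels has the form
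\[
\{\alpha(\ent(y,x,e)):e\in\St(y)\}\cap\N
\]
for some $x,y$. Take all unions of $Q$ sets of this form, with or without $L_0$ added. This is a definable family $\mathcal G$ of finite sets that contains every finite subset of $\mathcal L$.

Since $F(L)>L$, a number is in $\mathcal L$ iff it belongs to some $G\in\mathcal G$ with $G\subseteq\{L_0\}\cup F(G)$. So $\mathcal L$ is definable. The sets $G\cap\mathcal L$ form the desired family.
\end{proof}

\noindent From now on we identify $n$ with $L_n$ when we speak of definable relations on levels. By Lemma \ref{monadic}, formulas may use the order and the successor on levels, and may quantify over finite sets of levels. Define
\[
\mu(x):=\sum_nh_{n+1}(p_n(x)).
\]

\begin{lem}\label{shift} The functions $x\mapsto r(x)$, $(n,x)\mapsto d_n(x)$ and $\mu$ are definable.
\end{lem}
\begin{proof} By Lemma \ref{levels}(i), $x_n=\lambda_{L_n}(x)$. In particular $r$ is definable. Equality of factors of $w$ is definable, so for each fixed $b$ we can express that the return word to $L_n$ at $x_n$ is the $b$-th one. This defines $b_n(x)$. The digit $d_n(x)$ is determined by $b_{n+1}(x)$ and by the number of elements of $O_{L_n}\cap[x_{n+1},x_n)$, which is bounded. Finally, by Fact \ref{digits}, $\mu(x)$ is the unique $z\in O_{L_1}$ with $d_{n+1}(z)=d_n(x)$ for all $n$.
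\end{proof}

\noindent We compare $\mu$ with multiplication by $\theta$. Put
\[
\varepsilon_n(p):=h_{n+1}(p)-\theta h_n(p),\qquad \|\varepsilon_n\|:=\max_b|\varepsilon_n(b)|,\qquad E_n:=1+\sum_{i\leq n}\|\varepsilon_i\|.
\]
View $h_n$ and $\varepsilon_n$ as vectors indexed by the letters. Then $h_{n+1}=Mh_n$, where $M$ is the incidence matrix of $\tau$. Hence $\varepsilon_n=(M-\theta)h_n$ and $\varepsilon_{n+1}=M\varepsilon_n$.

\begin{lem}\label{bounded} If $(E_n)$ is bounded, then $(\tau,\Theta)$ witnesses that $w$ is of Pisot type.
\end{lem}
\begin{proof} We have $\varepsilon_n\to0$. Write the minimal polynomial of the algebraic integer $\theta$ as $P(X)=(X-\theta)R(X)$. The integer vectors $P(M)h_n=R(M)\varepsilon_n$ tend to $0$, so they vanish for large $n$. This is the required recurrence.

It follows that $h_n(1)=\Tr(\kappa\theta^n)$ for large $n$, with $0\neq\kappa\in\Q(\theta)$. Hence $\varepsilon_n(1)=\sum\kappa'(\theta'-\theta)(\theta')^n$, where $\theta'$ runs over the other conjugates of $\theta$, and $\kappa'\neq0$ is the corresponding conjugate of $\kappa$. By the invertibility of the Vandermonde matrix, each sequence $(\theta')^n$ is eventually a linear combination of shifts of $\varepsilon_n(1)$, and so tends to $0$. Thus $\theta$ is Pisot.
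\end{proof}

\begin{lem}\label{unbounded} If $(E_n)$ is unbounded, then there is a definable, non-decreasing and unbounded function $\delta:\N\to\N$ such that, for all large $X$ and all $Y\geq X$,
\begin{equation}\label{slow}
\delta(Y)\leq C\,(Y/X)^{1/3}\,\delta(X).
\end{equation}
\end{lem}
\begin{proof} The vectors $\varepsilon_n$ lie in the image of $M-\theta$. By the Perron--Frobenius theorem, $M$ has spectral radius less than $\theta$ on this subspace. So there is $\gamma\in(0,1)$ with $\|\varepsilon_{n+j}\|\leq C\theta^{\gamma j}\|\varepsilon_n\|$ for all $n,j$. Summing, we get
\begin{equation}\label{growth}
E_{n+j}\leq C\theta^{\gamma j}E_n.
\end{equation}
Set
\[
\Delta(x):=\mu(x)-\theta x=\sum_i\varepsilon_i(p_i(x))-\theta r(x),\qquad D(X):=\max_{x\leq X}|\Delta(x)|.
\]
We claim that $D(X)\asymp E_n$ for large $n$ and $U_n\leq X<U_{n+1}$. If $x<U_{n+1}$, then $p_i(x)$ is empty for $i>n$. So $D(X)\leq CE_n$.

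For the lower bound, fix $i$ and take a letter $b$ with $|\varepsilon_i(b)|=\|\varepsilon_i\|$. By Lemma \ref{levels}(ii), $\tau(1)$ has a proper prefix of the form $pb$. One of the words $p$ and $pb$, call it $q_i$, satisfies $|\varepsilon_i(q_i)|\geq\|\varepsilon_i\|/2$. Divide $\{0,\dots,n-1\}$ into four classes according to the parity of $i$ and the sign of $\varepsilon_i(q_i)$. For one class $I$,
\[
\Big|\sum_{i\in I}\varepsilon_i(q_i)\Big|\geq\frac{E_{n-1}-1}{8}.
\]
By Fact \ref{digits} there is $x<U_n$ such that $r(x)=0$, $p_i(x)=q_i$ for $i\in I$, and $p_i(x)$ is empty otherwise. Indeed, choose the letters $b_i$ downwards, starting from $b_i=1$ for $i\geq n$. If $i\in I$, then $p_{i+1}$ is empty, so $b_{i+1}=1$ by Lemma \ref{levels}(ii), and $q_i$ is allowed. Thus $D(X)\geq(E_{n-1}-1)/8$. The claim follows from \eqref{growth} and $E_n\to\infty$.

By the claim and \eqref{growth}, $D$ is unbounded, and there is $C_0$ such that
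\[
D(Y)\leq C_0(Y/X)^\gamma D(X)
\]
for all large $X$ and all $Y\geq X$. The definition of $D$ involves $\theta$, which we now eliminate. Fix a positive integer $k$ with $k-C_0k^\gamma\geq1$, and put
\[
\delta_0(X):=\max_{x\leq X}|\mu(kx)-k\mu(x)|=\max_{x\leq X}|\Delta(kx)-k\Delta(x)|.
\]
This function is non-decreasing, and it is definable by Lemma \ref{shift}. For large $X$,
\[
D(X)\leq kD(X)-D(kX)\leq\delta_0(X)\leq(k+C_0k^\gamma)D(X).
\]
So $\delta_0$ is unbounded and satisfies \eqref{slow} with exponent $\gamma$. Its $j$-th iterate satisfies \eqref{slow} with exponent $\gamma^j$. Let $\delta$ be such an iterate with $\gamma^j\leq1/3$.
\end{proof}

\begin{prop}\label{mult} If $(E_n)$ is unbounded, then multiplication is definable.
\end{prop}
\begin{proof} Fix $\delta$ as in Lemma \ref{unbounded}. The conclusion of Lemma \ref{levels} remains true if we replace $\tau$, $F$ and $L_n$ by $\tau^q$, $F^q$ and $L_{qn}$. Hence so do Lemmas \ref{monadic} and \ref{shift}. This replacement raises $\theta$ to the power $q$, and preserves the upper and lower bounds for $U_n/\theta^n$. We keep the same $\delta$. Taking $q$ large, we may therefore assume by \eqref{slow} that
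\begin{equation}\label{ratio}
\frac{\delta(U_{n+1})}{\delta(U_{n-1})}\leq C\theta^{2/3}\leq\frac{U_{m+1}}{U_m}
\end{equation}
for all large $n$ and all $m$.

For a level $m$, let $g(m)$ be the least level $n$ with $\delta(U_n)\geq U_m$. Then $g$ is definable and tends to infinity. For large $m$ we have $\delta(U_{g(m)-1})<U_m$, and so $\delta(U_{g(m)+1})<U_{m+1}$ by \eqref{ratio}. Hence for a suitable constant $m_0$, the definable function $f(m):=g(m+m_0)$ satisfies
\[
f(m+1)\geq f(m)+2\quad\text{for all }m.
\]
Consider the sets of levels
\[
\Omega_m:=\{f^j(f(m)+1):j\in\N\}.
\]
They are infinite, because $f(n)\geq2n$. They are pairwise disjoint, because $f$ is injective and $f(m)+1$ is not in its range. The relation $n\in\Omega_m$ is definable: it holds iff $n$ lies in a finite set of levels in which every element is either $f(m)+1$ or the image under $f$ of a smaller element of the set.

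Now let $G=\{z_1,\dots,z_k\}$ be a finite subset of $\N$. Take $n$ with $G\subseteq[0,U_{n+1})$. Choose levels $t_0<\dots<t_k$ and $\ell_{i,m}\in\Omega_m\cap(t_{i-1},t_i)$ for $1\leq i\leq k$ and $m\leq n$. For each possible digit $d$ and each possible value $j$ of $r$, put
\[
Z:=\{t_0,\dots,t_k\},\qquad Z_d:=\{\ell_{i,m}:d_m(z_i)=d\},\qquad Z'_j:=\{t_i: i\geq1,\ r(z_i)=j\}.
\]
A number $z<U_{n+1}$ is determined by $r(z),d_0(z),\dots,d_n(z)$. So $z\in G$ iff $z<U_{n+1}$ and there are consecutive elements $t<t'$ of $Z$ such that
\[
t'\in Z'_{r(z)}\quad\text{and}\quad Z_{d_m(z)}\cap\Omega_m\cap(t,t')\neq\emptyset\ \text{ for all }m\leq n.
\]
The number of sets of levels used here does not depend on $G$. By Lemmas \ref{monadic} and \ref{shift}, a single definable family thus contains every finite subset of $\N$. Apply Fact \ref{criteria}(ii).
\end{proof}

\begin{proof}[Proof of Theorem A] Since the theory of $(\N,+,\cdot)$ is undecidable, (i) implies (ii). By Proposition \ref{mult} and Lemma \ref{bounded}, (ii) implies (iii). By Fact \ref{pisotdec}, (iii) implies (i).

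Suppose that these conditions hold and $w$ is not periodic. We have just seen that the number $\theta$ from Lemma \ref{levels} is Pisot. Let $(\sigma,\Phi)$ be another presentation, with dominant eigenvalue $\beta$. Then $\beta$ and $\theta$ are multiplicatively dependent. This is due to Durand \cite{cobham}, and in our setting it can be seen as follows.

Take a non-empty word $v$ such that $v1$ is a prefix of the fixed point of $\sigma$, and put $t_n:=|\Phi\sigma^n(v)|$. Then $\alpha(t_n)\geq|\Phi\sigma^n(1)|\geq t_n/C$. For large $n$, let $m=m(n)$ be maximal with $t_n\in O_{L_m}$. Then $m(n)\to\infty$ and $t_n\leq CL_{m+1}\leq C\theta^m$. So $t_n=h_m(p)$ for one of finitely many non-empty prefixes $p$ of $u$. Both $t_n/\beta^n$ and each $h_m(p)/\theta^m$ have positive limits. Hence $n\log\beta$ has only finitely many limit points modulo $\log\theta$, and $\log\beta/\log\theta$ is rational.

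Thus $\beta^a$ is Pisot for some $a\geq1$. If $\beta'\neq\beta$ is a conjugate of $\beta$, then $|\beta'|<\beta$ by the Perron--Frobenius theorem. So $(\beta')^a$ is a conjugate of $\beta^a$ different from $\beta^a$, and $|\beta'|<1$. Hence $\beta$ is Pisot.
\end{proof}

\section{Proof of Theorem B}

Now let $w$ be arbitrary. For a one-sided word $\xi$, numbers $y,x,x'\in\N$ and $e\in\St(y)$, set
\[
t(e):=\max\{0,\ \ent(y,x,e)-\ent(y,x',e)\}.
\]
If we allow $\alpha$ to take the value $\infty$, this makes sense for every $\xi$. For $\xi=T^aw$, the finite set $\St(y)$ and the function $t$ are definable uniformly in $a,y,x,x'$.

\begin{lem}\label{fiber} Let $Y\subseteq X_w$ be an infinite minimal subshift. Let $\eta,\eta_1,\dots,\eta_k\in Y$, not necessarily distinct, have the same image in its maximal equicontinuous factor, and let $N\in\N$. Then there are $a,y,x,x'\in\N$ such that, for $\xi=T^aw$, we have $\xi[0,N)=\eta[0,N)$, the set $\St(y)$ has exactly $k$ elements $e_1<\dots<e_k$, and
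\[
\xi[t(e_i),t(e_i)+N)=\eta_i[0,N)\quad\text{for }i=1,\dots,k.
\]
\end{lem}
\begin{proof} First let $\xi$ be the restriction of $\eta$ to $\N$. It is recurrent and not periodic, because $Y$ is minimal and infinite. We claim that for all $i$ and $L$ there are $s\geq s'$ in $O_L$ with
\begin{equation}\label{pattern}
\xi[s-s',s-s'+N)=\eta_i[0,N).
\end{equation}
Let $V$ and $V'$ be the cylinders given by $\eta[0,L)$ and $\eta_i[0,N)$, and take $s,s'\in\Z$ as in Fact \ref{veech}. By minimality there are arbitrarily large $j$ for which $T^j\eta$ is as close to $\eta$ as we wish. Adding such a $j$ to both $s$ and $s'$ makes $s'\geq0$. Adding another to $s$ alone makes $s\geq s'$. Both changes preserve the three open conditions in Fact \ref{veech}. This proves the claim.

For $i=1,\dots,k$ in turn, choose a record $e_i$ with $\sum_{j<i}(e_j+s_j)\ll e_i$, and then $s_i\geq s'_i$ in $O_{\alpha(e_i)}$ satisfying \eqref{pattern}. Both $(e_i,s_i)_i$ and $(e_i,s'_i)_i$ are spread. Put $y:=\sum e_i$, $x:=\sum s_i$ and $x':=\sum s'_i$. By Proposition \ref{coding}, $\St(y)=\{e_1,\dots,e_k\}$ and $t(e_i)=s_i-s_i'$. So the conclusion holds for this $\xi$.

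The conclusion depends only on $\xi[0,x+N)$ and on the values $\alpha(d)$ for $0<d\leq\max\{x,y\}$. These values are finite, so they are determined by a finite prefix of $\xi$. Every prefix of $\xi$ occurs in $w$. Hence we can replace $\xi$ by a suitable $T^aw$.
\end{proof}

\begin{proof}[Proof of Theorem B] (i) Suppose there is no such $C$. For $p=(a,y,x,x',N)$ and $\xi=T^aw$, put $I_p:=\St(y)$ and
\[
e\sim_pe'\quad:\Longleftrightarrow\quad\xi[t(e),t(e)+N)=\xi[t(e'),t(e')+N).
\]
This is a definable family of finite sets with equivalence relations.

Let $n\geq2$. By assumption, some minimal $Y\subseteq X_w$ has $n$ distinct points in one fiber over its maximal equicontinuous factor. Then $Y$ is infinite, since finite subshifts are equicontinuous. After applying a power of $T$, these points have distinct restrictions to some interval $[0,N)$. Apply Lemma \ref{fiber} to arbitrary finite sequences of them. It shows that every finite linear order with an equivalence relation having at most $n$ classes is isomorphic to some $(I_p,<,\sim_p)$. As $n$ was arbitrary, the theory of $\Nw$ is undecidable by Fact \ref{criteria}(i).\\

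\noindent (ii) Let $Y\subseteq X_w$ be infinite, minimal and weakly mixing. Its maximal equicontinuous factor is a point, so Lemma \ref{fiber} applies to any points of $Y$. Fix $\eta\in Y$ and a finite set $G=\{j_1,\dots,j_k\}\subseteq\N$. For the restriction of $\eta$ to $\N$, choose a record $c$ larger than every $j_i$, and put $L:=\alpha(c)$ and $N:=c+L$. Let $\eta_i:=T^{c-j_i}\eta$. Since $c$ is a record, the first occurrence of $\eta[0,L)$ in $\eta_i[0,N)$ is at position $j_i$. With $a,y,x,x'$ from Lemma \ref{fiber} and $\xi=T^aw$, we get
\[
G=\big\{j\in\N:\ O_L\cap[t(e),t(e)+j]=\{t(e)+j\}\text{ for some }e\in\St(y)\big\}.
\]
The right side is definable uniformly in $a,y,x,x',L$. By Fact \ref{criteria}(ii), multiplication is definable.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bf} D. Berend and C. Frougny, \emph{Computability by finite automata and Pisot bases}, Math. Systems Theory 27 (1994), 275--282.
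\bibitem{bgg} E. B\"orger, E. Gr\"adel and Y. Gurevich, \emph{The classical decision problem}, Springer, 1997.
\bibitem{bh} V. Bruy\`ere and G. Hansel, \emph{Bertrand numeration systems and recognizability}, Theoret. Comput. Sci. 181 (1997), 17--43.
\bibitem{buchi} J. R. B\"uchi, \emph{Weak second-order arithmetic and finite automata}, Z. Math. Logik Grundlagen Math. 6 (1960), 66--92.
\bibitem{ccdo} O. Carton, J.-M. Couvreur, M. Delacourt and N. Ollinger, \emph{Linear recurrence sequence automata and the addition of abstract numeration systems}, arXiv:2406.09868.
\bibitem{ct} O. Carton and W. Thomas, \emph{The monadic theory of morphic infinite words and generalizations}, Inform. and Comput. 176 (2002), 51--65.
\bibitem{chacon} R. V. Chacon, \emph{Weakly mixing transformations which are not strongly mixing}, Proc. Amer. Math. Soc. 22 (1969), 559--562.
\bibitem{dt} J.-M. Dumont and A. Thomas, \emph{Syst\`emes de num\'eration et fonctions fractales relatifs aux substitutions}, Theoret. Comput. Sci. 65 (1989), 153--169.
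\bibitem{durand98} F. Durand, \emph{A characterization of substitutive sequences using return words}, Discrete Math. 179 (1998), 89--101.
\bibitem{cobham} F. Durand, \emph{A generalization of Cobham's theorem}, Theory Comput. Syst. 31 (1998), 169--185.
\bibitem{durand13} F. Durand, \emph{Decidability of uniform recurrence of morphic sequences}, Internat. J. Found. Comput. Sci. 24 (2013), 123--146.
\bibitem{dhs} F. Durand, B. Host and C. Skau, \emph{Substitutional dynamical systems, Bratteli diagrams and dimension groups}, Ergodic Theory Dynam. Systems 19 (1999), 953--993.
\bibitem{er} C. C. Elgot and M. O. Rabin, \emph{Decidability and undecidability of extensions of second (first) order theory of (generalized) successor}, J. Symbolic Logic 31 (1966), 169--181.
\bibitem{fh} A. Fornasiero and P. Hieronymi, \emph{A fundamental dichotomy for definably complete expansions of ordered fields}, J. Symbolic Logic 80 (2015), 1091--1115.
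\bibitem{baire} P. Hieronymi, \emph{An analogue of the Baire Category Theorem}, J. Symbolic Logic 78 (2013), 207--213.
\bibitem{hs} P. Hieronymi and C. Schulz, \emph{A strong version of Cobham's theorem}, Proceedings of STOC 2022.
\bibitem{hw} P. Hieronymi and E. Walsberg, \emph{Interpreting the monadic second order theory of one successor in expansions of the real line}, Israel J. Math. 224 (2018), 39--55.
\bibitem{kno} T. Karimov, J. Nieuwveld and J. Ouaknine, \emph{Rich sequences and decidability of arithmetic theories}, arXiv:2609.20415.
\bibitem{shallit} J. Shallit, \emph{The logical approach to automatic sequences}, Cambridge University Press, 2022.
\bibitem{veech} W. A. Veech, \emph{The equicontinuous structure relation for minimal abelian transformation groups}, Amer. J. Math. 90 (1968), 723--732.
\bibitem{villemaire} R. Villemaire, \emph{The theory of $\langle\N,+,V_k,V_l\rangle$ is undecidable}, Theoret. Comput. Sci. 106 (1992), 337--349.
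\end{thebibliography}

\end{document}
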